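\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\ann}{Ann}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\MM}{M}
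\DeclareMathOperator{\GL}{GL}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}

\begin{document}
\title{A Motzkin--Taussky theorem for three commuting matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1955, Motzkin and Taussky showed that every pair of commuting matrices over an algebraically closed field is a limit of simultaneously diagonalizable pairs. For triples this is false. We prove that it becomes true after a flat base change: over $\Fp$, every finite-dimensional module over a finite-dimensional commutative algebra with three generators becomes smoothable after a finite free extension of that algebra. Over any algebraically closed field, the same holds up to an arbitrarily small relative error. Both statements fail for four generators.

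This lets us transfer inequalities from diagonal matrices to all commuting triples, over every field. For example, three commuting $d\times d$ matrices have a centralizer of dimension at least $d$ and generate an algebra of dimension at most $d$. We also obtain sharp lower bounds for self-Ext, self-Tor, symmetric powers, Koszul homology, and colengths of powers of ideals in three variables.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}

\subsection{An overview of the Motzkin--Taussky theorem and its three matrix analog}

Fix an algebraically closed field $k$, and write $\cC(n,d)$ for the variety of $n$-tuples of commuting matrices in $\MM_d(k)$.

\begin{question}\label{qn:motivating}
Does every point of $\cC(n,d)$ lie in the Zariski closure of the simultaneously diagonalizable tuples?
\end{question}

For $n\leq2$ the answer is yes, because $\cC(2,d)$ is irreducible. This is the \textbf{Motzkin--Taussky theorem} \cite{MT}, also proved in \cite{Gerstenhaber}. It reduces any semicontinuous inequality for commuting pairs to a computation with diagonal matrices. Thus a commuting pair generates an algebra of dimension at most $d$, which is Gerstenhaber's theorem, and it has a centralizer of dimension at least $d$ (see \cite{NS}).

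For $n\geq4$ the answer is no, and Gerstenhaber's inequality already detects this: the matrix units $E_{13},E_{14},E_{23},E_{24}\in\MM_4(k)$ commute and generate an algebra of dimension $5$.

For $n=3$ the answer is again no, but the known reason is only a count of parameters. The variety $\cC(3,d)$ is irreducible for $d\leq10$ in characteristic $0$ \cite{Sivic} and reducible for $d\geq30$ \cite{Guralnick,HO}. Whether Gerstenhaber's inequality nevertheless holds for triples is the long-standing Gerstenhaber problem. Since reducibility blocks the geometric argument, Rajchgot and Satriano \cite{RS} approached it through commutative algebra, and settled it for extensions of a simple module by a cyclic module, among other cases. Further classes are treated in \cite{RSS,CSS,CLS}. The best general bound in the literature is $2d-2$, due to Luo, Song, and Zeng \cite{LSZ} and building on \cite{LLSZ}.

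Our aim is to repair the geometric argument. The two inequalities above are unaffected by a finite free extension of the algebra that the matrices generate, since such an extension multiplies both sides by its rank. So it is natural to ask Question \ref{qn:motivating} again, now allowing such an extension.

\begin{definition}\label{def:smoothable}
Let $A$ be a finitely generated $k$-algebra. A finite-dimensional $A$-module $M$ is \emph{smoothable} if the matrices by which a finite set of generators of $A$ acts on $M$ lie in the Zariski closure of the simultaneously diagonalizable tuples.
\end{definition}

Polynomials in simultaneously diagonalizable matrices are simultaneously diagonalizable, so the choice of generators does not matter. Direct sums of smoothable modules are smoothable, and a smoothable module satisfies $\dim A/\ann(M)\leq\dim M$.

\subsection{Summary of the main results}

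Our main result is the following analog of the Motzkin--Taussky theorem.

\begin{theorem}\label{thm:main}
Let $k=\Fp$, let $R$ be a finite-dimensional $k$-algebra generated by three elements, and let $M$ be a finite-dimensional $R$-module. Then there is an $R$-algebra $R'$, free of finite positive rank over $R$, such that $M\otimes_RR'$ is a smoothable $R'$-module.
\end{theorem}

To put this in terms of matrices, take $R=k[X,Y,Z]\subseteq\MM_d(k)$ and let $q$ be the rank of $R'$. The generators of $R'$ act on $M\otimes_RR'$ by $q\times q$ block matrices with entries in $R$. The theorem says that these block matrices, \emph{together with} $X^{\oplus q},Y^{\oplus q},Z^{\oplus q}$, form a limit of simultaneously diagonalizable tuples.

Over other fields we prove the same statement up to an arbitrarily small error.

\begin{theorem}\label{thm:approx}
Let $k$ be any algebraically closed field, let $R$ and $M$ be as in Theorem \ref{thm:main}, and let $\epsilon>0$. Then there are an $R$-algebra $R'$, free of finite positive rank, a finitely generated $k$-algebra $A$ surjecting onto $R'$, and a smoothable $A$-module $M'$ surjecting onto $M\otimes_RR'$, such that
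\[
\dim M'\leq(1+\epsilon)\dim(M\otimes_RR').
\]
\end{theorem}

We do not know whether one can take $\epsilon=0$ over every algebraically closed field. The number of generators, on the other hand, cannot be increased.

\begin{example}[Theorems \ref{thm:main} and \ref{thm:approx} fail for four generators]\label{ex:four}
Let $R$ be any finite-dimensional local $k$-algebra of embedding dimension at least $4$. It surjects onto $k[E_{13},E_{14},E_{23},E_{24}]$, and so acts on $M=k^4$. If $R'$ is free of rank $q$, then $M\otimes_RR'$ has dimension $4q$, while the image of $R'$ in its endomorphism ring has dimension $5q$. Hence every smoothable module surjecting onto $M\otimes_RR'$ has dimension at least $5q$.
\end{example}

So the conclusion of Theorem \ref{thm:main}, required for all modules, characterizes the finite-dimensional local $\Fp$-algebras of embedding dimension at most three.

Inequalities, unlike smoothings, lift from finite fields to all fields. We thereby obtain our second result, which has no error term and no restriction on $k$.

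\begin{theorem}\label{thm:inequalities}
Let $k$ be any field, let $S=k[x,y,z]$, and let $M$ be an $S$-module of finite dimension $d\geq1$. Then the following hold.
\begin{enumerate}
\item\label{it:end} $\dim S/\ann(M)\leq d\leq\dim\End_S(M)$.
\item\label{it:ext} For all $i\geq0$, both $\Ext^i_S(M,M)$ and $\Tor_i^S(M,M)$ have dimension at least $\binom3id$. Moreover, $\dim\Ext^1_S(M,M)\geq\dim\End_S(M)+2d$.
\item\label{it:sym} For all $j\geq1$, we have $\dim\Sym^j_S(M)\geq d$.
\item\label{it:ideal} If $M=S/I$ with $I=(f_1,\dots,f_r)$, then for all $j\geq1$ and $i\geq0$,
\[
\dim S/I^j\geq\binom{j+2}{3}d\qquad\text{and}\qquad\dim H_i(f_1,\dots,f_r;S)\geq\binom{r-3}{i}d,
\]
where $H_i$ denotes Koszul homology.
\end{enumerate}
\end{theorem}

Each of these is an equality for the coordinate ring of $d$ distinct rational points. The first inequality in (\ref{it:end}) answers the Gerstenhaber problem. The second shows that a maximal commutative subalgebra of $\MM_d(k)$ with three generators cannot have dimension less than $d$, as Courter's example \cite{Courter} does. For the sum of the Tor dimensions, the bound $8d$ follows from Walker's argument \cite{Walker} in characteristic other than $2$; part (\ref{it:ext}) bounds each term separately.

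The proofs of Theorems \ref{thm:main} and \ref{thm:approx} have three steps. In Section \ref{sec:curves} we regard $z$ as a parameter, and encode $M$ as a curve in a variety $\cY$ built from pairs of commuting matrices. In Section \ref{sec:reduction} we show that only a subset of $\cY$ of codimension two can produce modules that need three variables, and we move a cover of our curve off this subset. In Section \ref{sec:completing} we apply the Motzkin--Taussky theorem to the modules that result.

Several ingredients are borrowed. Treating one variable as a coordinate on a base line is the viewpoint of Wadsworth's proof of Gerstenhaber's theorem \cite{Wadsworth}. Our dimension count is modeled on the one showing that the Hilbert--Chow morphism of a surface is semismall. The root extraction in \S\ref{subsec:moving} is the usual device from semistable reduction.

The smoothing we construct takes place inside a family of threefolds. The following precise form of this fact is our key tool for Theorem \ref{thm:inequalities}.

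\begin{proposition}\label{prop:embedded}
Let $k=\Fp$, and let $M$ be a module over $S=k[x,y,z]$ of finite dimension $d\geq1$, supported at $\m=(x,y,z)$. Then there are a finitely generated flat $k[[s]]$-algebra $\cA$, a flat $k$-algebra map $S\to\cA_0:=\cA/s\cA$, and an $\cA$-module $\cM$ that is finite and free over $k[[s]]$, with the following properties:
\begin{enumerate}
\item $\cA_0/\m\cA_0$ is local of finite dimension $q\geq1$, and $\cM/s\cM\simeq M\otimes_S\cA_0$;
\item the geometric generic fiber of $\cM$ is the structure sheaf of $qd$ distinct points, at each of which the geometric generic fiber of $\Spec\cA$ is smooth of dimension three.
\end{enumerate}
\end{proposition}

We prove Proposition \ref{prop:embedded} in Section \ref{sec:completing} and Theorem \ref{thm:inequalities} in Section \ref{sec:inequalities}.

\subsection*{Notation}
Rings other than matrix and endomorphism rings are commutative and unital, and varieties are reduced. Applied to a module or an algebra, $\dim$ means vector space dimension; we say ``Krull dimension'' when that is intended. We keep the notation $S=k[x,y,z]$ and $\m=(x,y,z)$ throughout.

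\section{Reformulating the problem in terms of curves in a parameter space}\label{sec:curves}

In Sections \ref{sec:curves}--\ref{sec:completing}, the field $k$ is algebraically closed and $M$ is a nonzero finite-dimensional $S$-module supported at $\m$. Our goal in this section is to realize $M$ as the pullback of a universal module along a curve.

Let $H$ be the Hilbert scheme of $N$ points in $\AA^2=\Spec k[x,y]$. It is smooth and irreducible of dimension $2N$ \cite{Fogarty}. A point $(U,V)\in\cC(2,N)$ makes $k^N$ into a $k[x,y]$-module, which we denote by $F$.

\begin{definition}\label{def:Y}
Let $\cY^\circ\subseteq H\times\cC(2,N)\times\AA^N$ be the set of $(Z,U,V,v)$ such that $v$ generates $F$ and the annihilator of $v$ is the ideal of $Z$. Let $\cY$ be the closure of $\cY^\circ$.
\end{definition}

Let $\cZ=\Spec\cO\subseteq\cY\times\AA^2$ be the universal subscheme, so that $\cO$ is a sheaf of algebras on $\cY$, locally free of rank $N$. Let $\cF$ be the free sheaf of rank $N$ on $\cY$, with $x$ and $y$ acting by $U$ and $V$.

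\begin{lemma}\label{l:Y}
The variety $\cY$ is irreducible of dimension $N^2+2N$, and $\cF$ is an $\cO$-module. For every $(Z,U,V,v)\in\cY$ and every $w\in\AA^2$, the length of $Z$ at $w$ equals $\dim F_w$.
\end{lemma}

\begin{proof}
A point of $\cY^\circ$ amounts to a subscheme $Z\in H$ with a basis of its coordinate ring. So $\cY^\circ$ is the bijective image of a $\GL_N$-torsor over $H$, which gives the first claim.

The ideal of $\cZ$ kills $\cF$ at every point of $\cY^\circ$. As $\cY$ is reduced and $\cF$ is free, it kills $\cF$. For the same reason, each $g\in k[x,y]$ has the same characteristic polynomial on $\cO$ as on $\cF$. Choosing $g$ to separate the points in the supports of $Z$ and $F$ gives the last claim.
\end{proof}

Define
\[
\phi\colon\cO\to\cF,\quad g\mapsto gv,\qquad\text{and}\qquad\cN=\coker\phi .
\]
Then $\cN$ is an $\cO$-module whose fibers over $\cY^\circ$ vanish. Its pullback along a map $\Spec k[z]\to\cY$ is a module over $k[z][x,y]=S$. Every $M$ arises in this way.

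\begin{proposition}\label{prop:curve}
For some $N$ there is a morphism $\gamma\colon\AA^1=\Spec k[z]\to\cY$ such that $\gamma(c)\in\cY^\circ$ for all $c\neq0$ and $\gamma^*\cN\simeq M$.
\end{proposition}

\begin{proof}
Choose $e$ so that $x^e,y^e,z^e$ kill $M$. The ring $G=S/(x^e,y^e,z^e)$ is Artinian Gorenstein, so $M$ embeds in $G^{\oplus a}$ for some $a\geq1$. Put
\[
J=(x^e,y^e)\subseteq k[x,y],\qquad O=k[x,y]/J^a,\qquad N=\dim O.
\]
Since $x^e,y^e$ is a regular sequence, $O$ contains $J^{a-1}/J^a\simeq(k[x,y]/J)^{\oplus a}$. This gives embeddings of $S$-modules
\[
M\subseteq G^{\oplus a}\subseteq O\otimes_kk[z]/(z^e)\simeq z^{-e}O[z]/O[z].
\]
Let $\widetilde M\subseteq z^{-e}O[z]$ be the preimage of $M$. It is an $O[z]$-module that is free of rank $N$ over $k[z]$, and $\widetilde M/O[z]\simeq M$.

Choose a $k[z]$-basis of $\widetilde M$. In this basis $x$ and $y$ act by commuting matrices $U(z)$ and $V(z)$, and $1\in O[z]$ is a vector $v(z)$. Set $\gamma(z)=(\Spec O,U(z),V(z),v(z))$. Since $\widetilde M$ and $O[z]$ agree after inverting $z$, we have $\gamma(c)\in\cY^\circ$ for $c\neq0$. Hence $\gamma$ maps into $\cY$. Finally, $\gamma^*\phi$ is the inclusion $O[z]\subseteq\widetilde M$, whose cokernel is $M$.
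\end{proof}

We fix $N$ and $\gamma$ as in Proposition \ref{prop:curve}.

\section{Reducing three variables to two}\label{sec:reduction}

A curve in $\cY$ yields a module in three variables, but only two are needed near a point where $Z$ has embedding dimension at most one. We collect the remaining points into a set.

\begin{definition}\label{def:bad}
The \emph{bad locus} $\cB\subseteq\cY$ is the image of
\[
\supp\cN\cap\supp\textstyle\bigwedge^2\Omega_{\cZ/\cY}\subseteq\cZ .
\]
\end{definition}

Since $\cZ\to\cY$ is finite, $\cB$ is closed. A closed point $(Z,U,V,v)$ is bad exactly when there is a point $w\in\AA^2$ at which $Z$ has embedding dimension two \emph{and} $v$ fails to generate $F_w$. In particular, $\cB$ does not meet $\cY^\circ$.

Whenever $f\colon T\to\cY$ is a morphism such that $f^*\cO$ is free, we write $h$ for the determinant of $f^*\phi$. It is a function on $T$, well defined up to a unit. This section is devoted to the following theorem, which moves a cover of $\gamma$ off $\cB$. The curves $t=\text{constant}$ are the members of the moving family.

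\begin{theorem}\label{thm:family}
Let $\epsilon>0$. There are a normal irreducible affine surface $T=\Spec B$, a closed point $o\in T$, a morphism $f\colon T\to\cY$ with $f^*\cO$ free, elements $z,t\in B$, and an ideal $\fa\subseteq B$ containing $t$, such that:
\begin{enumerate}
\item\label{it:finite} $f^{-1}(\cB)$ is finite;
\item\label{it:smooth} $V(t,z)=V(t,h)=\{o\}$, and $t\colon T\to\AA^1$ is smooth at every generic point of $V(h)$;
\item\label{it:cover} $o\in V(\fa)$, the ring $B/\fa$ is flat over $k[z]$, and $f=\gamma\circ z$ on the scheme $\Spec B/\fa$;
\item\label{it:size} $\dim B/(t,h)\leq(1+\epsilon)\dim B/(\fa,h)$.
\end{enumerate}
If $k=\Fp$, we may take $\fa=(t)$.
\end{theorem}

The proof occupies \S\S\ref{subsec:codim}--\ref{subsec:moving}.

\subsection{Computing the codimension of the bad locus}\label{subsec:codim}

We use the following two facts, valid for all $n\geq1$ and in every characteristic.
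\begin{itemize}
\item The variety of pairs of commuting nilpotent $n\times n$ matrices is irreducible of dimension $n^2-1$.
\item The variety of length $n$ subschemes of $\AA^2$ supported at a given point is irreducible of dimension $n-1$.
\end{itemize}
In characteristic $0$ these are theorems of Baranovsky \cite{Baranovsky} and Brian\c{c}on \cite{Briancon}, respectively. In arbitrary characteristic both are proved by Premet \cite{Premet}. This is the only place where the number of variables is used in an essential way, apart from the final appeal to the Motzkin--Taussky theorem.

\begin{proposition}\label{prop:codim}
We have $\dim\cB\leq\dim\cY-2$.
\end{proposition}

\begin{proof}
Fix positive integers $n_1,\dots,n_r$ with sum $N$. By Lemma \ref{l:Y}, a point of $\cY$ whose subscheme has local lengths $n_1,\dots,n_r$ is determined by the following data:
\begin{enumerate}
\item[(a)] distinct points $w_1,\dots,w_r\in\AA^2$;
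\item[(b)] a decomposition $k^N=\bigoplus_iF_i$ with $\dim F_i=n_i$;
\item[(c)] for each $i$, a subscheme $Z_i$ of length $n_i$ supported at $w_i$;
\item[(d)] for each $i$, a pair of commuting nilpotent operators on $F_i$ and a vector $v_i\in F_i$.
\end{enumerate}
The space of all such data has dimension
\[
2r+\Big(N^2-\sum_in_i^2\Big)+\sum_i(n_i-1)+\sum_i(n_i^2-1+n_i)=N^2+2N=\dim\cY .
\]

At a bad point there is an index $i$ for which $Z_i$ has embedding dimension two and $v_i$ is not a cyclic vector. The first condition defines a proper closed subset of the irreducible variety in (c), since subschemes of a line do not satisfy it. The second defines a proper closed subset of the irreducible variety in (d), since a single Jordan block has a cyclic vector. These are conditions on different factors, so together they lower the dimension by at least two. There are finitely many choices of $n_1,\dots,n_r$ and $i$, and the result follows.
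\end{proof}

\subsection{Finding a surface that avoids the bad locus}\label{subsec:surface}

\begin{lemma}\label{l:surface}
There are a normal irreducible affine surface $T_1=\Spec B_1$, a morphism $(f,z)\colon T_1\to\cY\times\AA^1$, a height one prime $P\subseteq B_1$, and a closed point $o_1\in V(P)$ such that:
\begin{enumerate}
\item $f^{-1}(\cB)$ is finite and $f^*\cO$ is free;
\item $f=\gamma\circ z$ on $\Spec B_1/P$;
\item $z$ and $h$ vanish at $o_1$, and neither lies in $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D$ be the local ring of $\cY\times\AA^1$ at $(\gamma(0),0)$, and let $n$ be its Krull dimension. Let $\p$ be the ideal of the graph of $\gamma$, and let $\fb$ be the ideal of $\cB\times\AA^1$. Since $\gamma(c)\notin\cB$ for $c\neq0$, no non-maximal prime of $D$ contains both $\p$ and $\fb$.

We construct primes $\q_0,\dots,\q_{n-2}$ contained in $\p$ such that $D/\q_i$ has Krull dimension $n-i$ and $D/(\q_i+\fb)$ has Krull dimension at most $n-i-2$. By Proposition \ref{prop:codim}, we may take $\q_0=0$. Given $\q_i$ with $i<n-2$, prime avoidance provides an element $g\in\p$ outside $\q_i$ and outside every non-maximal minimal prime of $\q_i+\fb$. Take $\q_{i+1}$ to be a minimal prime of $\q_i+(g)$ contained in $\p$. Both Krull dimensions then satisfy the required bounds.

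The prime $\q_{n-2}$ defines an irreducible surface which contains the graph of $\gamma$ and, near $(\gamma(0),0)$, meets $\cB\times\AA^1$ in at most that point. In its normalization, choose an irreducible curve $V(P)$ mapping onto the graph, and a point $o_1\in V(P)$ over $(\gamma(0),0)$. Let $T_1$ be a sufficiently small affine neighborhood of $o_1$. The first two properties are clear. The third holds because the determinant of $\gamma^*\phi$ is nonzero, and vanishes at $z=0$ since $M\neq0$.
\end{proof}

\subsection{Moving the curve inside the surface}\label{subsec:moving}

Write $D_1$ for the local ring of $T_1$ at $o_1$, and $P^{(j)}$ for the $j$th symbolic power of $P$. Ideally, some $P^{(j)}$ is principal. The next lemma shows that this is so over $\Fp$, and is so up to a bounded error over every field.

\begin{lemma}\label{l:function}
There is a constant $c$ such that, for every $j\geq1$, some $\tau\in D_1$ satisfies the following:
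\begin{enumerate}
\item $\tau$ has order $j$ along $P$, and $\tau,zh$ is a system of parameters of $D_1$;
\item $\dim D_1/(\tau,h)\leq j\dim D_1/(P,h)+c$.
\end{enumerate}
If $k=\Fp$, then $P^{(j)}D_1$ is principal for some $j\geq1$, and any generator $\tau$ satisfies these conditions with $c=0$.
\end{lemma}

\begin{proof}
The ring $D_1/P^{(j)}D_1$ is Cohen--Macaulay of Krull dimension one, with multiplicity $j$ along $P$. Hence
\begin{equation}\label{eqn:symbolic}
\dim D_1/(P^{(j)},h)=j\dim D_1/(P,h).
\end{equation}
On a normal surface over $\Fp$, every Weil divisor has a positive multiple which is Cartier; this goes back to Artin \cite{Artin}, and is stated as \cite[Theorem 4.5]{Tanaka}. Together with \eqref{eqn:symbolic}, this proves the last assertion.

Now let $k$ be arbitrary. We first find $g\in\sqrt{(zh)}$ such that $g\notin P$ and $B_1/(g)$ is reduced. Let the elements $g_i$ generate the ideal $\sqrt{(zh)}$, and let $u_0=1,u_1,\dots,u_l$ generate the algebra $B_1$. Take $g$ to be a general linear combination of the products $g_iu_m$. These products define an immersion of $T_1\smallsetminus V(zh)$ into projective space. By Bertini's theorem, $V(g)$ is smooth away from $V(zh)$ and the finitely many singular points of $T_1$. Also, $g$ generates $\sqrt{(zh)}$ at each generic point of $V(zh)$, and $g\notin P$ because $zh\notin P$. So $B_1/(g)$ is generically reduced. It has no embedded primes since $B_1$ is normal, and hence it is reduced.

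Choose $b$ with $g^b\in(h)$. Let $\overline D=D_1/(g)$, let $\widetilde D$ be its normalization, and put $\delta=\dim\widetilde D/\overline D$. We claim that $c=b\delta$ works.

The ideal $L=P^{(j)}\overline D$ lies in no minimal prime of $\overline D$. Let $\tau$ be a general linear combination of generators of $P^{(j)}$. Then $\tau$ has order $j$ along $P$. Since $\widetilde D$ is semilocal and regular of Krull dimension one, $\tau$ also generates $L\widetilde D$. In particular $\tau$ is a nonzerodivisor on $\overline D$. As $V(zh)\subseteq V(g)$, this gives the first condition. Moreover, $\tau\overline D\subseteq L\subseteq\tau\widetilde D$, so $\dim L/\tau\overline D\leq\delta$.

Put $E=P^{(j)}D_1/\tau D_1$. Since $g\notin P$, we have $P^{(j)}\cap(g)=gP^{(j)}$, and so $E/gE\simeq L/\tau\overline D$. Therefore
\[
\dim E/hE\leq\dim E/g^bE\leq b\delta .
\]
Reducing the exact sequence $0\to E\to D_1/(\tau)\to D_1/P^{(j)}D_1\to0$ modulo $h$ and using \eqref{eqn:symbolic} gives the second condition.
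\end{proof}

The curve $\tau=0$ contains a thickening of $V(P)$, on which $f$ need not factor through $\gamma$. We correct this by extracting a root of $\tau$.

\begin{proof}[Proof of Theorem \ref{thm:family}]
Choose $j$ and $\tau$ as in Lemma \ref{l:function}, with $c\leq\epsilon j$. If $k=\Fp$, choose them so that $\tau$ generates $P^{(j)}D_1$. After multiplying by a unit of $D_1$, we may assume $\tau\in B_1$.

Let $t$ be a $j$th root of $\tau$ in an algebraic closure of the fraction field of $B_1$. Let $B_2$ be the integral closure of $B_1$ in the field obtained by adjoining $t$. It is a finite torsion-free $B_1$-module, say of rank $\rho$. Put $D_2=B_2\otimes_{B_1}D_1$.

The localization $(B_2)_P$ is a Dedekind domain, free of rank $\rho$ over the discrete valuation ring $(B_1)_P$. In it, the ideals generated by $t$ and by $P$ have the same $j$th power, so they are equal. Define
\[
\fa=B_2\cap t(B_2)_P=B_2\cap P(B_2)_P .
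\]
Then $\fa$ contains $t$ and $P$, and $B_2/\fa$ is a torsion-free $B_1/P$-module of rank $\rho$. Since $B_1/P$ is a domain containing $k[z]$, the ring $B_2/\fa$ is flat over $k[z]$. Since $P\subseteq\fa$, we have $f=\gamma\circ z$ on $\Spec B_2/\fa$.

We next compare dimensions. The ring $D_2$ is normal of Krull dimension two, so it is a maximal Cohen--Macaulay $D_1$-module of rank $\rho$. Computing multiplicities gives
\[
j\dim D_2/(t,h)=\dim D_2/(\tau,h)=\rho\dim D_1/(\tau,h),
\qquad
\dim D_2/(\fa,h)=\rho\dim D_1/(P,h).
\]
By Lemma \ref{l:function}, it follows that
\[
\dim D_2/(t,h)\leq(1+\epsilon)\dim D_2/(\fa,h).
\]
Each side is a sum over the points of $\Spec B_2$ above $o_1$, so the same inequality holds locally at one such point $o$. As $t$ and $h$ vanish at $o$, the local term on the left is positive, and hence $o\in V(\fa)$.

If $k=\Fp$, then every associated prime of $tD_2$ lies over $P$, and so $\fa D_2=tD_2$.

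Let $T=\Spec B$ be an affine neighborhood of $o$ in $\Spec B_2$, small enough that $V(t,zh)=\{o\}$ and, when $k=\Fp$, that $\fa B=tB$. All the required properties now hold, except perhaps the smoothness in (\ref{it:smooth}).

Let $\eta$ be a generic point of $V(h)$. The surface $T$ is smooth at $\eta$, so $t$ is smooth there if and only if $dt\neq0$ in $\Omega_{B/k}\otimes k(\eta)$. As $k$ is infinite, we can find $u\in B$ vanishing at $o$ such that $du\neq0$ at every such $\eta$. For $\lambda\in k$, we have
\[
d\big(t(1+\lambda u)\big)=dt+\lambda\,d(tu).
\]
If $dt=0$ at $\eta$, then $d(tu)=t\,du\neq0$ there, because $t(\eta)\neq0$. So for general $\lambda$, the displayed form is nonzero at every $\eta$. Replacing $t$ by $t(1+\lambda u)$ and inverting $1+\lambda u$ completes the proof.
\end{proof}

\section{Completing the proof of Theorems \ref{thm:main} and \ref{thm:approx}}\label{sec:completing}

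We begin with a local form of the Motzkin--Taussky theorem.

\begin{lemma}\label{l:planar}
Let $L$ be an algebraically closed field, let $A_L$ be a finitely generated $L$-algebra, and let $E$ be an $A_L$-module of finite dimension $n$. Suppose that, at each point of $\supp E$, the scheme $\Spec A_L$ is smooth of dimension three and $A_L/\ann(E)$ has embedding dimension at most two. Then $E$ is the special fiber of an $A_L$-module structure on $L[[s]]^n$ whose geometric generic fiber is the structure sheaf of $n$ distinct smooth points.
\end{lemma}

\begin{proof}
We may treat each point $w\in\supp E$ separately. By hypothesis, there are local parameters $u_1,u_2,u_3\in A_L$ at $w$ with $u_3E=0$. The variety $\cC(2,n)$ is irreducible \cite{MT}, and the pairs with $n$ distinct joint eigenvalues form a nonempty open subset. So the pair of matrices by which $u_1,u_2$ act on $E$ lifts to a commuting pair $U_1,U_2\in\MM_n(L[[s]])$ with $n$ distinct joint eigenvalues over $\overline{L((s))}$.

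The $U_i$ are nilpotent modulo $s$, so power series in them converge. Let the completed local ring $L[[u_1,u_2,u_3]]$ of $A_L$ at $w$ act through $(U_1,U_2,0)$. Every element then acts as a polynomial in $U_1$ and $U_2$ with coefficients in $L[[s]]$. Thus the geometric generic fiber is a sum of $n$ simple modules, distinguished by the values of $u_1$ and $u_2$. The corresponding points specialize to $w$, so they lie in the smooth locus.
\end{proof}

Fix $\epsilon>0$ and the data of Theorem \ref{thm:family}. Put
\[
A=B[x,y],\qquad\cN_T=f^*\cN,\qquad M'=\cN_T/t\cN_T .
\]
Thus $\cN_T$ is an $A$-module. As a $B$-module, it is the cokernel of a square matrix with determinant $h$.

\begin{lemma}\label{l:special-fiber}
The $A$-module $M'$ surjects onto $M\otimes_{k[z]}B/\fa$, and
\[
\dim M'\leq(1+\epsilon)\dim\big(M\otimes_{k[z]}B/\fa\big).
\]
If $\fa=(t)$, the surjection is an isomorphism.
\end{lemma}

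\begin{proof}
By Theorem \ref{thm:family}(\ref{it:cover}) and Proposition \ref{prop:curve}, we have $\cN_T/\fa\cN_T\simeq M\otimes_{k[z]}B/\fa$. This gives the first and last assertions.

Over a Cohen--Macaulay local ring of Krull dimension one, a square matrix whose determinant is a nonzerodivisor has a cokernel of the same length as the quotient by that determinant; see \cite[Appendix A.2]{Fulton}. Applying this to $B/(t)$ and $B/\fa$ at $o$, we find
\[
\dim M'=\dim B/(t,h)\qquad\text{and}\qquad\dim\cN_T/\fa\cN_T=\dim B/(\fa,h).
\]
The inequality is now Theorem \ref{thm:family}(\ref{it:size}).
\end{proof}

Let $n=\dim M'$. Let $\Rep$ be the affine $k$-scheme of algebra homomorphisms $A\to\MM_n$ that send $t$ to a scalar. A point of $\Rep$ over an algebraically closed field is called \emph{split} if its module is the structure sheaf of $n$ distinct points at which $t\colon\Spec A\to\AA^1$ is smooth.

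Ordered configurations of $n$ such points in a common fiber of $t$ form a smooth $k$-variety. The split points are the image of the product of this variety with $\GL_n$. Let $\Sigma\subseteq\Rep$ be the closure of that image.

\begin{proposition}\label{prop:closure}
The module $M'$, with any choice of basis, lies in $\Sigma$. In particular, it is smoothable.
\end{proposition}

\begin{proof}
Let $\widehat B$ be the completion of $B$ at $o$, and put $\widehat\cN=\cN_T\otimes_B\widehat B$. The sequence $t,h$ is regular in $\widehat B$. So $f^*\phi$ stays injective modulo $t$, and $t$ is a nonzerodivisor on $\widehat\cN$. Since $\widehat\cN$ is complete and $\widehat\cN/t\widehat\cN=M'$, it is free of rank $n$ over $k[[t]]$. It therefore defines a $k[[t]]$-point of $\Rep$ with special fiber $M'$. As $\Sigma$ is closed, it suffices to show that
\[
E=\widehat\cN\otimes_{k[[t]]}L,\qquad\text{where }L=\overline{k((t))},
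\]
lies in $\Sigma$.

We check the hypotheses of Lemma \ref{l:planar} for $A_L=A\otimes_{k[t]}L$. Write $\cZ_T\subseteq\Spec A$ for the pullback of $\cZ$. A point of $\supp E$ is an $L$-point $\xi$ of $\supp\cN_T\subseteq\cZ_T$ at which the value of $t$ is transcendental over $k$. Its image $\eta\in T$ lies in $V(h)$ and is not closed, so it is a generic point of $V(h)$.

By Theorem \ref{thm:family}(\ref{it:smooth}), the map $t\colon T\to\AA^1$ is smooth of relative dimension one at $\eta$. Hence $\Spec A_L$ is smooth of dimension three at $\xi$.

By Theorem \ref{thm:family}(\ref{it:finite}), we have $f(\eta)\notin\cB$. Hence $\Omega_{\cZ_T/T}$ is generated by one element at $\xi$. The exact sequence
\[
\Omega_{T/\AA^1}|_{\cZ_T}\to\Omega_{\cZ_T/\AA^1}\to\Omega_{\cZ_T/T}\to0
\]
then shows that $\cZ_T\times_{\AA^1}\Spec L$ has embedding dimension at most two at $\xi$. Since $E$ is a module on this scheme, the same is true of $A_L/\ann(E)$.

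By Lemma \ref{l:planar}, the module $E$ is a specialization of a split point, and so it lies in $\Sigma$. Split points are simultaneously diagonalizable, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:approx}]
Suppose first that $R$ is local. We can write $R=S/I$ with $\sqrt I=\m$, and we may assume $M\neq0$. With the notation above, set
\[
R'=R\otimes_{k[z]}B/\fa .
\]
This is a quotient of $A$, and it is flat over the Artinian local ring $R$. The ring $R'/\m R'=B/(\fa,z)$ is nonzero and finite-dimensional, so $R'$ is free of finite positive rank. Also $M\otimes_RR'=M\otimes_{k[z]}B/\fa$. Theorem \ref{thm:approx} now follows from Lemma \ref{l:special-fiber} and Proposition \ref{prop:closure}. When $k=\Fp$, we take $\fa=(t)$, so that $M'=M\otimes_RR'$. This gives Theorem \ref{thm:main}.

In general, write $R=\prod_iR_i$ with each $R_i$ local, and apply the local case to each factor. This gives algebras $R_i'$ of ranks $q_i$. Let $q$ be a common multiple of the $q_i$, and let $R'$ be the product in which $R_i'$ appears $q/q_i$ times. Then $R'$ is free of rank $q$ over $R$. Taking the corresponding product of the algebras $A$ and direct sum of the modules $M'$ finishes the proof.
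\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:embedded}]
Take $\fa=(t)$. The split points contain a dense open subset of $\Sigma$. By Proposition \ref{prop:closure}, there is therefore an irreducible curve in $\Sigma$ that passes through $M'$ and whose general point is split. Completing its normalization at a point over $M'$ gives a $k[[s]]$-point of $\Rep$ with special fiber $M'$ and split geometric generic fiber. Let $\cM$ be the corresponding module.

The scalar by which $t$ acts defines a map $k[t]\to k[[s]]$ sending $t$ into $(s)$. Set $\cA=A\otimes_{k[t]}k[[s]]$. This is flat over $k[[s]]$, because $A$ is flat over $k[t]$. Its special fiber $\cA_0=(B/(t))[x,y]$ is flat over $S$, and $\cA_0/\m\cA_0=B/(t,z)$ is local and finite-dimensional. By Lemma \ref{l:special-fiber}, we have $\cM/s\cM\simeq M\otimes_S\cA_0$. This module has dimension $qd$, so the geometric generic fiber consists of $qd$ points.
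\end{proof}

\section{Proof of Theorem \ref{thm:inequalities}}\label{sec:inequalities}

We first remove the hypothesis on the field.

\begin{lemma}\label{l:spread}
If Theorem \ref{thm:inequalities} holds over $\Fp$ for every prime $p$, then it holds over every field.
\end{lemma}

\begin{proof}
Suppose one of the inequalities fails over $k$. Choose a finitely generated subring $\Lambda\subseteq k$ over which $M$, and the $f_i$ if relevant, are defined. Each number in the inequality is the dimension of an image, a cokernel, or a homology module formed from finitely many maps between finitely generated $S$-modules. For Ext and Tor, we use a finite free resolution of $M$.

After enlarging $\Lambda$, all of these are defined over $\Lambda[x,y,z]$. By generic freeness, after inverting one element of $\Lambda$, all the modules, images, cokernels, and homology modules involved are free over $\Lambda$. Their formation then commutes with every base change of $\Lambda$. The residue field of $\Lambda$ at a maximal ideal is finite, so the inequality also fails over some $\Fp$.
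\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inequalities}]
By Lemma \ref{l:spread}, we may assume $k=\Fp$. Every quantity in the theorem is a sum of contributions from the points of $\supp M$. After a translation, we may thus assume that $M$ is supported at $\m$. In part (\ref{it:ideal}), this means that $\sqrt I=\m$, that $f_1,\dots,f_r\in I$ generate $IS_\m$, and that the Koszul homology is taken over $S_\m$.

Choose $\cA$, $\cM$, and $q$ as in Proposition \ref{prop:embedded}. Put $W=k[[s]]$, and let $K$ be an algebraic closure of $k((s))$. We use two elementary facts. First, by flatness,
\begin{equation}\label{eqn:scale}
\dim(E\otimes_S\cA_0)=q\dim E
\end{equation}
for every finite-dimensional $S$-module $E$ supported at $\m$. Second, a finitely generated $W$-module $\mathcal E$ satisfies $\dim_k\mathcal E/s\mathcal E\geq\dim_K(\mathcal E\otimes_WK)$. If $C$ is a complex of flat $W$-modules with finitely generated homology, then $H_i(C)/sH_i(C)$ injects into $H_i(C/sC)$, and so
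\begin{equation}\label{eqn:semicont}
\dim_kH_i(C/sC)\geq\dim_KH_i(C\otimes_WK).
\end{equation}

(\ref{it:end}) The image of $\cA$ in $\End_W(\cM)$ is a free $W$-module. Over $K$ it becomes the algebra of diagonal matrices, so its rank is $qd$. It surjects onto the image of $\cA_0$ in $\End_k(\cM/s\cM)$, which is $(S/\ann M)\otimes_S\cA_0$ by flatness. By \eqref{eqn:scale}, we get $q\dim S/\ann(M)\leq qd$. The other inequality is the case $i=0$ of part (\ref{it:ext}).

(\ref{it:ext}) Let $P_\bullet$ be a resolution of $\cM$ by finitely generated free $\cA$-modules. Since $\cA$ and $\cM$ are flat over $W$, it remains a resolution modulo $s$. The complex $C=\Hom_\cA(P_\bullet,\cM)$ consists of finite free $W$-modules. By flat base change, the cohomology of $C/sC$ is $\Ext^i_S(M,M)\otimes_S\cA_0$. The cohomology of $C\otimes_WK$ is the self-Ext of $qd$ distinct smooth points on a threefold, which has dimension $\binom3iqd$. Now \eqref{eqn:scale} and \eqref{eqn:semicont} give the bound for Ext. The same argument applied to $P_\bullet\otimes_\cA\cM$ gives the bound for Tor.

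On either fiber, we have
\[
\dim H^1-\dim H^0=\operatorname{rank}C^1-\operatorname{rank}C^0-\operatorname{rank}(C^1\to C^2).
\]
The last rank can only drop on the special fiber. On the generic fiber the left side equals $2qd$, which proves the remaining inequality.

(\ref{it:sym}) The module $\Sym^j_\cA(\cM)$ is finitely generated over $W$, and its formation commutes with base change. Its special fiber is $\Sym^j_S(M)\otimes_S\cA_0$, and its geometric generic fiber has dimension $qd$. The bound follows from \eqref{eqn:scale}.

(\ref{it:ideal}) By Nakayama's lemma over $W$, a lift of $1\in\cA_0/I\cA_0=\cM/s\cM$ generates $\cM$. So $\cM\simeq\cA/\cI$ for some ideal $\cI$, and flatness gives $\cI/s\cI=I\cA_0$. The ring $\cA/\cI^j$ is finite over $W$. Its special fiber is $(S/I^j)\otimes_S\cA_0$. Its geometric generic fiber has length $\binom{j+2}{3}$ at each of $qd$ points. This gives the first inequality.

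For the second, note that $\cA/\cI$ is local, since it is finite over $W$ with local special fiber. Let $\n\subseteq\cA$ be the corresponding maximal ideal. Lift each $f_l$ to $\widetilde f_l\in\cI$. By Nakayama's lemma, the lifts generate $\cI\cA_\n$. Let $C$ be their Koszul complex over $\cA_\n$. Its terms are flat over $W$, and its homology is finitely generated over $\cA/\cI$, hence over $W$. By flat base change, $H_i(C/sC)$ has dimension $q\dim H_i(f_1,\dots,f_r;S_\m)$.

At each of the $qd$ points of the geometric generic fiber, the $r$ lifts generate the maximal ideal of a regular local ring of Krull dimension three. Each point therefore contributes $\binom{r-3}{i}$ to the dimension of $H_i(C\otimes_WK)$. We conclude by \eqref{eqn:semicont}.
\end{proof}

\section{Some further consequences and questions}\label{sec:further}

We first translate Theorem \ref{thm:inequalities} back into the language of matrices.

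\begin{corollary}\label{cor:matrices}
Let $k$ be any field, and let $X,Y,Z\in\MM_d(k)$ commute.
\begin{enumerate}
\item If $k[X,Y,Z]$ is a maximal commutative subalgebra of $\MM_d(k)$, then its dimension is exactly $d$.
\item The symmetric matrices $Q$ for which $QX$, $QY$, and $QZ$ are all symmetric form a vector space of dimension at least $d$.
\item The Zariski tangent space at $(X,Y,Z)$ to the scheme of commuting triples has dimension at least $d^2+2d$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $M$ be the $S$-module defined by the triple. A maximal commutative subalgebra is its own centralizer, so the first claim follows from Theorem \ref{thm:inequalities}(\ref{it:end}).

The space in the second claim is dual to $\Sym^2_S(M)$, so Theorem \ref{thm:inequalities}(\ref{it:sym}) applies.

The tangent space in the third claim is the space of $1$-cocycles in the Koszul complex of the operators $[X,-]$, $[Y,-]$, $[Z,-]$ on $\MM_d(k)$. This complex computes $\Ext^*_S(M,M)$. So the tangent space has dimension $d^2-\dim\End_S(M)+\dim\Ext^1_S(M,M)$, and Theorem \ref{thm:inequalities}(\ref{it:ext}) applies.
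\end{proof}

For a single matrix, the second statement is the classical theorem of Taussky and Zassenhaus \cite{TZ}.

Next, recall that by work of Iarrobino \cite{Iarrobino}, not every finite subscheme of $\AA^3$ is a flat limit of reduced schemes. Over $\Fp$, each of them is covered by such a limit.

\begin{corollary}\label{cor:cover}
Every finite subscheme of $\AA^3$ over $\Fp$ has a finite faithfully flat cover that is a flat limit of reduced schemes.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main} with $M=R$. Then $R'$, as a module over itself, is a limit of simultaneously diagonalizable tuples. The vector $1\in R'$ is cyclic, and being cyclic is an open condition. The tuples with this cyclic vector define a flat family of finite schemes, and the diagonalizable ones among them are reduced.
\end{proof}

\begin{remark}
The hypothesis $k=\Fp$ is used only in Lemma \ref{l:function}, to make a multiple of a curve on a normal surface Cartier. Over other algebraically closed fields this can fail, for instance on the cone over an elliptic curve.
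\end{remark}

This leaves the following question, which our method does not answer.

\begin{question}
Does Theorem \ref{thm:main} hold over $\mathbb C$? Over $\Fp$, can the rank of $R'$ be bounded in terms of $\dim R$ and $\dim M$?
\end{question}

Finally, for $n\geq4$ commuting $d\times d$ matrices, the best constant $c_n$ such that the algebra they generate has dimension at most $c_nd$ satisfies
\[
\binom{n-2}{\lfloor(n-2)/2\rfloor}\leq c_n\leq\frac{\Gamma(n)}{\Gamma((n+1)/2)^2}
\]
by \cite{LLSZ,LSZ}. Theorem \ref{thm:inequalities} shows that for $n=3$ the expression on the left is the correct value. By Example \ref{ex:four}, smoothing cannot decide whether the same is true for larger $n$.

\end{document}
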